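# From the Vicsek particle system to self-organized hydrodynamics, at every noise level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Degond and Motsch formally derived the equations of self-organized hydrodynamics (SOH) from the time-continuous Vicsek model. We prove this limit for constant alignment frequency, starting from the particle system itself. The result holds in dimensions two and three, for every noise level, for the original normalized alignment rule, and on every time interval on which the SOH solution is smooth with positive density. The main step is a proof that the flocking states of the kinetic equation are spectrally stable at all wave numbers and all noise levels.

## 1. Introduction

### 1.1 The model

Let $d\in\{2,3\}$, $\mathbb S=\mathbb S^{d-1}$ and $P_{\omega^\perp}=I-\omega\otimes\omega$. Let $\kappa>0$ be the ratio of alignment frequency to angular diffusivity. The observation kernel $K\ge0$ is even, bounded and compactly supported, with $\int K=1$ and
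$$\int\operatorname{osc}_\ell K\le C\ell\quad(\ell\le1),\qquad \operatorname{osc}_\ell K(x)=\sup_{|y|<\ell}|K(x+y)-K(x)|.$$
This includes the normalized indicator of a ball of any radius. Put $K_\varepsilon=\varepsilon^{-d}K(\cdot/\varepsilon)$.

In the hydrodynamic scaling of [8], the particle system on $\mathbb T^d\times\mathbb S$ is
$$dX_i=\omega_i\,dt,\qquad d\omega_i=P_{\omega_i^\perp}\circ\Big(\frac\kappa\varepsilon\frac{J_i}{|J_i|}dt+\sqrt{\frac2\varepsilon}\,dB_i\Big),\qquad J_i=\frac1N\sum_{j=1}^NK_\varepsilon(X_i-X_j)\omega_j.\tag{P}$$
Fix any convention for $J_i=0$. By Girsanov's theorem, (P) has a weak solution, unique in law. Its kinetic equation is
$$\varepsilon(\partial_t+\omega\cdot\nabla_x)f=Q_\varepsilon(f):=\Delta_\omega f-\kappa\nabla_\omega\cdot\big(fP_{\omega^\perp}\Omega_\varepsilon[f]\big),\qquad \Omega_\varepsilon[f]=\frac{K_\varepsilon*j[f]}{|K_\varepsilon*j[f]|},\tag{K}$$
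where $j[f]=\int\omega f\,d\omega$.

Let $M_\Omega$ be the probability density proportional to $e^{\kappa\omega\cdot\Omega}$. The formal theorem of [8] says that $f\to\rho M_\Omega$, where $|\Omega|=1$ and
$$\partial_t\rho+c_1\nabla_x\cdot(\rho\Omega)=0,\qquad \rho(\partial_t\Omega+c_2\Omega\cdot\nabla_x\Omega)+\kappa^{-1}P_{\Omega^\perp}\nabla_x\rho=0.\tag{SOH}$$
The constants $c_1,c_2$ are recalled in (2.7).

### 1.2 Previous results

Local smooth solutions of (SOH) were constructed in [7].

The mean-field limit is known for the *non-normalized* force [2]. For the normalized force, Briant, Diez and Merino-Aceituno [4] proved local well-posedness and a short-time mean-field limit, for Lipschitz kernels and fixed $\varepsilon$. Global results either assume that the flux never vanishes [10] or concern spatially homogeneous solutions [9].

The passage from the kinetic equation to (SOH) was treated by Jiang, Xiong and Zhang [14] and, with a fluid coupling, by Jiang, Luo and Zhang [13]. Both papers work in the class of solutions satisfying $j[f^\varepsilon]=j[\rho M_\Omega]$ exactly, at all times. This is a hypothesis on the solution rather than on the data. It prescribes the alignment direction and makes the collision operator linear.

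Stability under inhomogeneous perturbations is known for related models in restricted regimes: for the isotropic state [3], and when transport dominates [12, 17]. For the normalized model, Griette and Motsch [11] observed no band formation numerically and noted that the lack of an entropy obstructs the analysis.

### 1.3 New results

Let $(\rho,\Omega)$ be any $C^\infty$ solution of (SOH) on $[0,T]\times\mathbb T^d$ with $\rho>0$ and $\int\rho=1$. Put $f^0=\rho M_\Omega$. The constants $C,\varepsilon_0$ below depend only on this solution, $T$, $\kappa$ and $K$.

**Theorem A (particles to SOH).** *Let $\varepsilon\le\varepsilon_0$, and let the particles initially be independent with law $f^0(0)$. With probability at least $1-C\varepsilon^{-89}/N$, no $J_i$ vanishes on $[0,T]$ and, in Wasserstein distance,*
$$\sup_{t\le T}W_1\Big(\frac1N\sum_i\delta_{(X_i(t),\omega_i(t))},\ f^0(t)\Big)\le C\varepsilon .$$
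*In particular, (P) converges to (SOH) when $\varepsilon\to0$ with $N\ge\varepsilon^{-90}$.*

**Theorem B (kinetic equation to SOH).** *If $\varepsilon\le\varepsilon_0$ and $\|f(0)-f^0(0)\|_{L^2}\le\varepsilon^6$, then (K) has a unique solution in $C([0,T];L^2)\cap L^2_{t,x}H^1_\omega$. It satisfies $|K_\varepsilon*j[f]|\ge1/C$ and $\sup_{t\le T}\|f-f^0\|_{L^2}\le C\varepsilon$.*

For fixed $\Omega\in\mathbb S$, write $M=M_\Omega$, $u=\omega\cdot\Omega$, $\nabla=\nabla_\omega$, $\langle g\rangle=\int gM\,d\omega$ and $\langle g,h\rangle=\langle g\bar h\rangle$. Let
$$Ag=-M^{-1}\nabla\cdot(M\nabla g),$$
and let $\Pi$ be the orthogonal projection onto $\{B\cdot\omega:B\perp\Omega\}$. Linearizing (K), with $\varepsilon=1$, at a constant state $\rho M$ in the direction $Mg\,e^{ik\cdot x}$ gives
$$\mathcal L_{k,\alpha}g=-ik\cdot\omega\,g-A(g-\alpha\Pi g),\qquad\alpha=\hat K(k)\in[-1,1].$$

**Theorem C (stability of flocks).** *For all $\kappa>0$, $k\ne0$ and $\alpha\in[-1,1]$, the spectrum of $\mathcal L_{k,\alpha}$ lies in $\{\operatorname{Re}\lambda<0\}$.*

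The difficulty in Theorem C is the absence of momentum conservation. The operator $A$ does not commute with $\Pi$, so collisions are not dissipative in the norm that transport preserves.

The exponents in Theorems A and B are not optimized. We do not treat angle-dependent alignment frequencies or times after singularities form.

Besides the generalized collision invariants of [8], interpreted as in [1], we use several classical techniques: test-function bounds for spectral gaps [6], exponentially weighted space-time estimates [16], truncated Hilbert expansions [5], and mollified empirical measures [18].

## 2. The operator $A$

### 2.1 Moments

Let $p_j=d-1+2j$. Let $E_j$ be expectation for the probability on $[-1,1]$ proportional to $(1-u^2)^{p_j/2-1}e^{\kappa u}du$. Thus $E_0$ describes $u$ under $M$. The operator
$$A_j=-(1-u^2)\partial_u^2+\big(p_ju-\kappa(1-u^2)\big)\partial_u$$
has Dirichlet form $E_j[(1-u^2)|\eta'|^2]$.

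Put $u_j=E_ju$ and $n_j=\kappa/u_j$. From $E_jA_ju=E_jA_ju^2=0$ we get
$$E_j(1-u^2)=\frac{p_j}{n_j},\qquad n_j=p_j+1+\kappa u_{j+1},\qquad \operatorname{Var}_ju=1-u_j^2-\frac{p_j}{n_j}.\tag{2.1}$$
Hence $n_j\ge\max\{p_j+1,\ p_j/(1-u_j^2)\}$. For $j\geq1$ we also have $n_j-n_{j-1}-1=n_j\operatorname{Var}_ju>0$. Define
$$w=\kappa u_1,\quad b=n_1\operatorname{Var}_1u,\quad r=wb=\kappa^2\operatorname{Var}_1u,\quad\delta=u_0-u_1,$$
$$\sigma^2=1/n_0,\quad a=n_0-1,\quad\gamma=n_1-1,\quad\Lambda=1+\tfrac23\gamma .$$
Then $3\le\Lambda\le\gamma$, $n_1\le\frac32\Lambda$, $n_1\le\frac43\gamma$, and
$$\begin{gathered}n_0=d+w,\qquad\gamma=n_0+b,\qquad\kappa^2=wn_1,\qquad \operatorname{Var}_0u=\frac{d-r}{n_0^2},\\ \kappa\delta=\frac{w(1+b)}{n_0}=1-n_0\operatorname{Var}_0u\le1,\qquad\frac\kappa\delta=\frac{n_0n_1}{1+b}.\end{gathered}\tag{2.2}$$

**Lemma 1.** *We have $b\le1$ and $r\le(d+1)/2$. If $d=2$, then $r+b\ge1$.*

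*Proof.* Let a dot denote $\kappa\partial_\kappa$. Since $\partial_\kappa u_1=\operatorname{Var}_1u$, we have $\dot w=w(1+b)$ and $\dot n_1=n_1(1-b)$. Therefore
$$\dot b=(1-b)(d+1+b)-2r,\qquad\dot r=w\big(d+1-(d-1)b-2r\big).$$
As $\kappa\to0$, $(b,r)\to(1,0)$. Now $\dot b<0$ wherever $b>1$, and $\dot r<0$ wherever $r>(d+1)/2$. For $d=2$, the quantity $\dot r+\dot b=w(3-3b-2r)+(1-b)(3+b)$ is positive wherever $r+b<1$. ∎

### 2.2 Spectral gaps

*Sector $\ell$* is spanned by the functions $Y\eta(u)$, where $Y$ is a homogeneous harmonic polynomial of degree $\ell$ on $\Omega^\perp$. For $d=2$, only $\ell=0,1$ occur. Write $h^{(\ell)}$ for the component of $h$ in sector $\ell$. The sectors are orthogonal, and
$$A(Y\eta)=Y\big(A_\ell+\ell(\ell+d-2)+\ell\kappa u\big)\eta.\tag{2.3}$$

**Lemma 2.** *We have $A\ge n_0/2$ on mean-zero functions of sector 0, and $A\ge\gamma$ on sectors $\ell\ge2$. If $q$ is in sector 1 and $\Pi q=0$, then*
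$$\|\nabla q\|^2\ge\Lambda\|q\|^2,\qquad\|\nabla q\|^2-\kappa\langle(u-u_1)|q|^2\rangle\ge(\gamma+a)\|q\|^2.\tag{2.4}$$
*For such $q$, every $h$, and every $k_\perp\perp\Omega$,*
$$|\langle(k_\perp\cdot\omega)h,q\rangle|\le|k_\perp|\gamma^{-1/2}\|\nabla(h-h^{(1)})\|\,\|q\|.\tag{2.5}$$

*Proof.* The ground-state representation with the positive function $e^{-\Phi}$ gives, as quadratic forms,
$$A_j\ge(1-u^2)(\Phi''-\Phi'^2+\kappa\Phi')-p_ju\Phi'.\tag{2.6}$$
Apply this to $A_{j+1}$ with $p=p_{j+1}$ and $\Phi'=\kappa(2-zu)/p$, where $0<z<1$. We obtain $A_{j+1}+2\kappa u\ge\kappa z$ provided
$$(\kappa/z)\,G\ge p(p+1),\qquad G=\min_\pm(2\mp z)(p-2\pm z).$$
We check this condition in two cases.

- For $j=1$, take $z=u_2$, so that $\kappa/z=n_2$ and $p\in\{5,6\}$. If $z\le0.6$, then $G\ge p$ and $n_2\ge p+1$. Otherwise $G\ge p-1$ and $n_2\ge p/0.64$.
- For $j=0$, take $z=u_1/2$, so that $\kappa/z=2n_1\ge2(p+1)$. Here $G\ge p/2$ unless $p=3$ and $u_1>0.7$. In that case $G\ge1.25$ and $n_1\ge3/0.51$.

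Now $(A_j\eta)'=(A_{j+1}+p_j+2\kappa u)\eta'$. Applying this identity to eigenfunctions gives
$$\operatorname{gap}A_1\ge p_1+\kappa u_2=\gamma,\qquad\operatorname{gap}A_0\ge d-1+w/2\ge n_0/2.$$
On sector 2, (2.3) gives $A\ge2d+\kappa u_2\ge\gamma$, and the Dirichlet form increases with the azimuthal number $\ell$.

On sector 1, $A$ acts as $A_1+d-1+\kappa u$, and $\Pi q=0$ means $E_1\eta=0$. This gives the second inequality in (2.4). For the first, (2.6) with $\Phi=\kappa u$ gives $\kappa u\ge-A_1/(d+1)$, so that $A\ge\frac23A_1+1$.

In (2.5), only $h^{(0)}$ and $h^{(2)}$ contribute, and constants contribute nothing. The gap of $A_1$ gives
$$\|(k_\perp\cdot\omega)(h^{(0)}-E_1h^{(0)})\|^2\le\gamma^{-1}\langle(k_\perp\cdot\omega)^2|\nabla h^{(0)}|^2\rangle\le\frac{|k_\perp|^2}{(d-1)\gamma}\|\nabla h^{(0)}\|^2 .$$
For $d=3$, the sector-2 part of $(k_\perp\cdot\omega)q$ has norm at most $\frac12|k_\perp|\|q\|$. Since $\frac12+\frac14\le1$, Cauchy–Schwarz completes the proof. ∎

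### 2.3 The defect of momentum conservation

For $B\perp\Omega$, put $\varphi_B=B\cdot\omega/\sigma$. Fix a unit vector $B=n$ and write $\varphi=\varphi_n$. Then $\|\varphi\|=1$ and $A\varphi=(a+\kappa(u-u_1))\varphi$.

The generalized collision invariant of [8] is the sector-1 function $\psi$ with $A\psi=a_*\varphi$. We choose $a_*>0$ so that $\langle\psi,\varphi\rangle=1$. Put
$$\chi=\varphi-\psi,\qquad D=\|\nabla\chi\|^2=a-a_*>0,$$
and define $\psi_B,\chi_B$ linearly in $B$. The function $\chi$ is orthogonal to all affine functions of $\omega$. Moreover,
$$\langle\nabla q,\nabla\chi\rangle=\langle\nabla q,\nabla\varphi\rangle=\kappa\langle q,(u-u_1)\varphi\rangle\qquad\text{whenever }\Pi q=0 .$$
Taking $q=\chi$ gives $D\le\sqrt r\|\chi\|\le\sqrt{rD/\Lambda}$, so $D\le r/\Lambda$. The constants of [8] are
$$c_1=u_0,\qquad c_2=\langle u\varphi\psi\rangle=u_1-D/\kappa<c_1.\tag{2.7}$$

Since $w\ge r$ and $w+b\ge2\sqrt r$, we have
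$$n_0\ge d+r,\qquad n_1\ge d+1+2\sqrt r,\qquad 3\Lambda\ge3+2d+4\sqrt r.$$
The resulting upper bounds for $r/\Lambda$, $r/\Lambda^2$ and $r/(\Lambda n_0n_1)$ are increasing on $0\le r\le(d+1)/2$. Evaluate them at the right endpoint, and use $a_*\ge1+r-D\ge1+2D$. This gives, for all $\kappa$,
$$D\le0.41,\qquad\|\chi\|^2\le\frac D\Lambda\le0.096,\qquad\frac D{n_0n_1}\le0.02,\qquad D\le0.23\,a_*.\tag{2.8}$$

## 3. Spectral stability

**Proposition 3.** *Let $V\not\equiv0$ be a real affine function of $\omega$, and let $\alpha\in[-1,1]$. If $iVg+A(g-\alpha\Pi g)=0$, then $g=0$.*

*Proof.* Suppose $g\neq0$. If $\Pi g=0$, pairing with $g$ shows that $g$ is constant and $Vg=0$, which is impossible. So $\Pi g\ne0$. Write
$$V=V_0+k_\perp\cdot\omega,\qquad V_0=\tau+\kappa\beta(u-u_1),\qquad v=|k_\perp|,\qquad m=\|V_0\|_\infty .$$
By complex conjugation we may assume $\beta\ge0$.

If $d=3$, split $g$ into even and odd parts under reflection in a plane containing $\Omega$ and $k_\perp$. After normalization, we may therefore assume in both dimensions that
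$$g=\varphi+h,\qquad\Pi h=0,\qquad v':=k_\perp\cdot n\in\{0,v\},$$
with $v'=v$ if $d=2$. Write $h=h_1+ih_2$, $c=\langle h_1\rangle$, $\tilde h=h_1-c$, and $\alpha=1-2s$ with $s\in[0,1]$. The equation becomes
$$A(h_1+2s\varphi)=Vh_2,\qquad Ah_2=-V(\varphi+h_1).\tag{3.1}$$

Define
$$\|F\|_*=\sup\{|\langle F,q\rangle|:\langle q\rangle=0,\ \Pi q=0,\ \|\nabla q\|=1\},\qquad E=\|V\chi\|_*^2.$$
By Lemma 2,
$$E\le\frac D\Lambda\Big(\frac{m^2}\Lambda+\frac{v^2}\gamma\Big).\tag{3.2}$$
Finally, set
$$L=\max(v,0.8m)>0,\qquad\bar\tau=\tau/L,\qquad y=\gamma\beta/L .$$
Note that $|\bar\tau|\le m/L\le1.25$. Steps 2 and 3 will show that $L=v$. Steps 4 and 5 then contradict the inequality obtained in Step 1.

**Step 1: energy inequalities.** Put $Y=-\langle\nabla h_1,\nabla\chi\rangle$. Pairing the equation with $g$ and taking real parts gives
$$\|\nabla h\|^2=(1+2s)Y-2sa.\tag{3.3}$$
Thus $Y^2\le D\|\nabla h\|^2\le3DY$, and so $0\le Y\le3D\le a-D$. Pairing the first equation of (3.1) with $\chi$ gives $Y-2sD=-\langle V\chi,h_2\rangle$. Hence
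$$\|\nabla h\|^2\le-\langle\nabla h_1,\nabla\chi\rangle,\qquad\|\nabla h\|^2\le-\langle V\chi,h_2\rangle.\tag{3.4}$$
The first inequality implies $\|\nabla(h_1+\chi/2)\|^2\le D/4$. Consequently,
$$Y\le D,\quad\|\nabla h_2\|^2\le E,\quad\|\nabla(h_1-h_1^{(1)})\|^2\le\frac D4,\quad\|\tilde h-h_1^{(1)}\|^2\le\frac D{2n_0}.\tag{3.5}$$

We claim that, for every real $\xi$ with $\Pi\xi=0$,
$$\langle V(2\varphi+2c-\chi),\xi\rangle^2\le\max\big\{E\|\nabla\xi\|^2,\ D\|V\xi\|_*^2\big\}.\tag{3.6}$$
Let $\zeta\in\ker\Pi$ satisfy $\langle\nabla\zeta,\nabla q\rangle=\langle V\chi,q\rangle$ for all $q\in\ker\Pi$, so that $\|\nabla\zeta\|^2=E$. Put $\theta=D/(D+E)$, $q_1=2\tilde h+(1-\theta)\chi$ and $q_2=2h_2+\theta\zeta$. By (3.4),
$$\|\nabla q_1\|^2+\|\nabla q_2\|^2\le(1-\theta)^2D+\theta^2E=\frac{DE}{D+E}.$$
By the second equation of (3.1),
$$\langle V(2\varphi+2c-\chi),\xi\rangle=-\langle q_1,V\xi\rangle-\langle\nabla q_2,\nabla\xi\rangle .$$
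Cauchy–Schwarz bounds the square of the right side by a convex combination of the two quantities in (3.6). This proves the claim.

**Step 2: we show that**
$$\tfrac43y^2-y\bar\tau\le\tfrac14.\tag{3.7}$$
This is immediate if $y\le0.1$, so assume $y>0.1$. Put $q=h+s\chi$. Then (3.3) reads
$$\|\nabla q\|^2+\operatorname{Re}\langle\nabla q,\nabla\chi\rangle+s(1-s)D+2sa_*=0.\tag{3.8}$$
It follows that $s\le D/(8a_*)\le0.03$. Also, $q$ is not constant: otherwise $s=0$, $h$ is constant, and $V(\varphi+h)=0$.

The equation can be written as $iVg+A(q+s\chi)+2sa_*\varphi=0$. Pairing with $q^{(1)}+s\chi$ gives $\operatorname{Re}\langle Vg,q^{(1)}+s\chi\rangle=0$. Insert $g=\varphi+q-s\chi$ and use (3.8) to obtain
$$\beta\|\nabla q\|^2-\operatorname{Re}\langle Vq,q^{(1)}\rangle=s\big[-\beta(2a_*-sD)-s\langle V_0\chi^2\rangle+\langle(k_\perp\cdot\omega)h_1,\chi\rangle\big].$$
By (2.5), (3.5) and (2.8), the last two terms in the bracket total at most
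$$(sm+v/2)D/\Lambda\le0.54LD/\Lambda\le0.19La_*/\gamma.$$
The first term is at most $-0.199La_*/\gamma$. So the left side is nonpositive.

Put $z_1=\|q^{(1)}\|$ and $z_2=\|\nabla(q-q^{(1)})\|$, which are not both zero. By (2.4) and (2.5),
$$\big(\beta(\gamma+a)-\tau\big)z_1^2-v\gamma^{-1/2}z_1z_2+\beta z_2^2\le0.$$
Hence $\beta(\beta(\gamma+a)-\tau)\le v^2/(4\gamma)$. Since $a\ge\gamma-2\ge\gamma/3$, this proves (3.7).

**Step 3: we show that $L=v$.** Put $U=\langle u\tilde h\rangle$ and $e=\tau+v'\sigma c$. Pairing the second equation of (3.1) with $1$ and with $\varphi$ gives
$$(\tau+\kappa\beta\delta)c+v'\sigma+\kappa\beta U=0,\qquad e=\beta Y-\langle\nabla h_2,\nabla\chi\rangle-\langle(k_\perp\cdot\omega)\varphi,\tilde h\rangle .$$
The variance of $(k_\perp\cdot\omega)\varphi$ is $v^2(3/n_1-1/n_0)$ if $v'=v$, and $v^2/n_1$ if $v'=0$. Both are at most $2v^2/n_1$. By (3.2), (3.5) and (2.8), the last two terms in $e$ have total size at most
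$$\sqrt{DE}+v\sqrt{D/(n_0n_1)}\le(0.154+0.142)L.$$
Therefore
$$-0.3\le e/L\le0.3+0.096y.\tag{3.9}$$

The first moment equation and the definition of $e$ give
$$\tau(1+c^2)=e-2v'\sigma c-\kappa\beta(\delta c^2+cU).$$
By (2.2) and (3.5), $U^2\le D/(2n_0^2)$ and $\kappa/\delta\le\frac32n_0^2$. Thus
$$\kappa|cU|\le\kappa\delta c^2+\frac{\kappa U^2}{4\delta}\le\kappa\delta c^2+\frac3{16}D.$$
Using also $\kappa\beta\delta\le yL/3$, we obtain
$$-0.3-0.018y-2\sigma|c|-\tfrac23yc^2\le\bar\tau(1+c^2)\le0.3+0.114y+2\sigma|c|.\tag{3.10}$$

Suppose $\bar\tau\ge0.94$. Then (3.7) gives $y\le0.97\bar\tau$, so $\bar\tau(\bar\tau-0.3-0.114y)>0.503$. But the discriminant condition for the upper bound in (3.10) makes this quantity at most $\sigma^2\le\frac12$. Hence $\bar\tau<0.94$, and (3.7) gives $y<0.912$.

Since $\kappa(1-u_1)=n_1u_1(1-u_1)\le\gamma/3$,
$$\max V_0/L\le\bar\tau+y/3<1.25 .$$

Next, $-\min V_0/L=-\bar\tau+\varkappa y$, where $\varkappa=(\kappa+w)/\gamma$. From $\kappa^2=w(\gamma+1)$ and $\gamma\ge w+2$ we get $\varkappa\le2$. If $n_0\le4$, then $w/\gamma\le\frac12$, so $\varkappa\le\frac12+\sqrt{2/3}<1.32$. There are two cases.

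- If $0.23\le y<0.912$, then (3.7) gives $-\bar\tau+2y\le\frac1{4y}+\frac23y<1.25$.
- If $y<0.23$, then (3.10) bounds $-\bar\tau$ by the top eigenvalue of $\begin{pmatrix}0.305&\sigma\\\sigma&0.154\end{pmatrix}$. This eigenvalue is at most $0.941$, and at most $0.74$ when $n_0\ge4$. Both $0.941+1.32\cdot0.23$ and $0.74+2\cdot0.23$ are less than $1.25$.

Thus $m<1.25L$, which forces $L=v$. We have shown that
$$v>0,\qquad m\le\tfrac54v,\qquad e\le0.39v.\tag{3.11}$$

**Step 4: contradiction for $d=3$.** Let $\xi$ be the sector-2 part of $(k_\perp\cdot\omega)\varphi$. By (2.1) and (2.3),
$$\langle V\xi\rangle=0,\qquad\langle V\varphi,\xi\rangle=\|\xi\|^2=v^2/n_1,\qquad\|\nabla\xi\|^2=2(n_1-2)\|\xi\|^2 .$$
Write $\chi=\eta(u)\varphi$, so that $E_1\eta=0$ and $E_1\eta^2=\|\chi\|^2$. Since $E_1(1-u^2)^2=24/(n_1n_2)\le\frac32(E_1(1-u^2))^2$,
$$\frac{|\langle V\chi,\xi\rangle|}{\|\xi\|^2}=\frac{|E_1[(1-u^2)\eta]|}{E_1(1-u^2)}\le\frac{\|\chi\|}{\sqrt2}\le0.22 .$$
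The functions $V_0\xi$ and $(k_\perp\cdot\omega)\xi$ are orthogonal and have no sector-0 part. Hence $\|V\xi\|_*^2\le(m^2+v^2)\|\xi\|^2/\Lambda$.

Insert these bounds in (3.6). Using (3.2), (3.11), $D\le2/\Lambda$ and $\Lambda\le2(n_1-2)$, we get
$$1.78^2\le\frac{41}{16}\cdot\frac{108\,n_1(n_1-2)}{(2n_1+1)^3}.$$
The right side is decreasing for $n_1\ge5$ and is less than $3.12$ at $n_1=5$. The left side exceeds $3.16$. This is a contradiction.

**Step 5: contradiction for $d=2$.** Take $\xi=u-u_0$, so that $\|\nabla\xi\|=\sigma$. Direct computation gives
$$-\langle V(2\varphi+2c-\chi),\xi\rangle=2v\sigma\delta\,(1+z-p),\qquad z=\frac D{2\kappa\delta},\qquad p=\frac{c\kappa\beta\operatorname{Var}_0u}{v\sigma\delta}.$$
By (2.2), Lemma 1 and $D\le wb/\Lambda$,
$$z\le\frac{n_0}{4\Lambda}\le\frac38,\qquad\frac D{\delta^2}\le2zn_0n_1,\qquad\frac{\kappa\operatorname{Var}_0u}\delta=\frac{n_1(2-r)}{n_0(1+b)}\le\frac{n_1}{n_0}.$$
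If $c\le0$, then $p\le0$. If $c>0$, then $cv\sigma=e-\tau$, and (3.7) and (3.11) give
$$p\le\frac{n_1}\gamma\,y\Big(\frac ev-\bar\tau\Big)\le\frac43\Big(0.39y+\frac14-\frac43y^2\Big)\le0.38 .$$

Divide (3.6) by $(2v\sigma\delta)^2$. The left side is then at least $(0.62+z)^2$. The first term on the right is
$$\frac E{4v^2\delta^2}\le\frac z2\,\frac{n_1}\Lambda\Big(\frac{25}{16}\frac{n_0}\Lambda+\frac{n_0}\gamma\Big)\le2.51z,$$
which is less than $(0.62+z)^2$ for $z\le\frac38$.

For the second term, separating the two sectors gives
$$\|V\xi\|_*^2\le v^2\sigma^2D/\kappa^2+2\sigma^2m^2\operatorname{Var}_0u.$$
So this term is at most $z^2+\frac{25}{16}zn_1/n_0$. This is also less than $(0.62+z)^2$, because $n_1\le2n_0$ implies
$$z\Big(\frac{25n_1}{16n_0}-1.24\Big)\le\frac{(25/16-0.62)\,n_1}{4\Lambda}<0.36<0.62^2 .$$
This contradicts (3.6). ∎

**Proof of Theorem C.** The operator $\mathcal L_{k,\alpha}$ is a bounded perturbation of $-A$. Its spectrum is discrete, and the part in $\operatorname{Re}\lambda\ge0$ is bounded uniformly in $\alpha$. By Proposition 3 there are no imaginary eigenvalues. Hence the total multiplicity in $\operatorname{Re}\lambda>0$ is independent of $\alpha$. It is zero at $\alpha=0$, since $\operatorname{Re}\langle\mathcal L_{k,0}g,g\rangle\le0$. ∎

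### Long waves

The operator $\mathcal L_{0,1}=-A(I-\Pi)$ vanishes on $\mathcal N=\{c+\varphi_B\}$. Its compression to $\mathcal N^\perp$ is self-adjoint and negative definite. So $0$ is a semisimple eigenvalue, and the rest of the spectrum is negative.

The spectral projection $\Pi_0$ onto $\mathcal N$ is the projection that preserves the pairings with $1$ and all $\psi_B$. Define $SF\in\mathcal N^\perp$ by $\langle\nabla SF,\nabla q\rangle=\langle F,q\rangle$ for $q\in\mathcal N^\perp$. Then $AS=I-\Pi_0$, and $SAh=h$ for $h\in\mathcal N^\perp$.

**Lemma 4.** *Let $V=v_0+k\cdot\omega\not\equiv0$ and $(c,B)\ne0$ be real, with $\Pi_0V(c+\varphi_B)=0$. Put $h_*=-SV(c+\varphi_B)$. Then $k\ne0$ and*
$$\|\nabla h_*\|^2+\langle h_*,V\chi_B\rangle\ge0,$$
*with strict inequality if $B=0$.*

*Proof.* If $k=0$, the hypothesis gives $v_0(c+\varphi_B)=0$, which is impossible. If $B=0$, then $Ah_*=-cV\ne0$, and strictness follows.

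By the reflection symmetry used above, it suffices to treat each parity class separately. On its part of $\mathcal N$, the operator $\Pi_0(k\cdot\omega)$ is either the scalar $c_2k\cdot\Omega$ or the matrix
$$\begin{pmatrix}c_1k\cdot\Omega&\sigma|k_\perp|\\\sigma|k_\perp|&c_2k\cdot\Omega\end{pmatrix}.$$
Its eigenvalues are simple, by (2.7). Analytic perturbation theory [15, II.2.3 and VII.1.3] therefore gives eigenpairs of $\mathcal L_{\eta k,1}$ with
$$\lambda=i\eta v_0+O(\eta^2),\qquad g_\eta=c+\varphi_B+O(\eta).$$
Write $g_\eta=c_\eta+\varphi_{B_\eta}+h_\eta$ with $h_\eta\in\mathcal N^\perp$. Applying $S$ to the eigenvalue equation gives $h_\eta=i\eta h_*+O(\eta^2)$. Pairing that equation with $g_\eta-\chi_{B_\eta}$ gives
$$-\operatorname{Re}\lambda\,\|g_\eta\|^2=\|\nabla h_\eta\|^2-\operatorname{Re}\langle(\lambda+i\eta k\cdot\omega)h_\eta,\chi_{B_\eta}\rangle=\eta^2\big(\|\nabla h_*\|^2+\langle h_*,V\chi_B\rangle\big)+O(\eta^3).$$
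The left side is nonnegative by Theorem C. ∎

## 4. The linear estimate with variable direction

Now let $\Omega=\Omega(t,x)$, extended smoothly to $t\in\mathbb R$ so that it is independent of $t$ for large $|t|$. The objects $M,A,\Pi,\Pi_0,S$ depend smoothly on $(t,x)$. Put
$$\mathcal X=L^2_{t,x}H^1_\omega,\qquad\mathcal X'=L^2_{t,x}H^{-1}_\omega,\qquad\mathcal T=\varepsilon(\partial_t+\omega\cdot\nabla_x),$$
$$\mathcal P_\Gamma g=\mathcal Tg+\varepsilon\Gamma g+A(g-\Pi K_\varepsilon*g).$$

**Proposition 5.** *There are $C,\Gamma_0,\varepsilon_0$ such that, for $\Gamma\ge\Gamma_0$, $\varepsilon\le\varepsilon_0$ and $g\in\mathcal X$,*
$$\min(1,\varepsilon\Gamma)\|g\|_{\mathcal X}\le C\|\mathcal P_\Gamma g\|_{\mathcal X'}.$$

*Proof.* We may take $g$ real. Write $G=\|g\|_{\mathcal X}$ and $F=\|\mathcal P_\Gamma g\|_{\mathcal X'}$. Let $(v_0,k)$ be $\varepsilon$ times the Fourier variables of $(t,x)$. Let $\eta>0$ be a small number, to be fixed below.

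A multiplier with a smooth compactly supported symbol in $(v_0,k)$ is convolution with a kernel whose first absolute moment is $O(\varepsilon)$. Its commutator with a Lipschitz operator-valued function of $(t,x)$ is therefore $O(\varepsilon)$. The same holds for $K_\varepsilon*$.

**High frequencies.** For fixed $\Omega$, $\operatorname{Re}\lambda\ge0$ and $|(\lambda,k)|\ge\eta/2$, we claim that
$$\|g\|_{H^1}\le C_\eta\|(\lambda-\mathcal L_{k,\hat K(k)})g\|_{H^{-1}}.\tag{4.1}$$
Otherwise, take a violating sequence with $\|g_n\|_{H^1}=1$. Pairing with $g_n$ gives $\|\nabla g_n\|^2\le C\|g_n\|^2+o(1)$. So a subsequence converges in $L^2$ to some $g\ne0$.

If $(\lambda_n,k_n)$ stays bounded, the limit contradicts Theorem C or the description of $\mathcal L_{0,1}$. Otherwise, division by $|(\lambda_n,k_n)|$ gives $(\lambda'+ik'\cdot\omega)g=0$ with $(\lambda',k')\neq0$, which forces $g=0$. This proves (4.1).

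Suppose now that $\varepsilon\Gamma\ge\eta$, or that $g$ has Fourier support in $|(v_0,k)|\ge\eta$. Take a finite smooth partition of unity $\theta_j(\Omega(t,x))$, with $\Omega$ close to a constant $\Omega_j$ on each support. Up to an error $O(\varepsilon G)$, the frequencies of $\theta_jg$ lie in the range of (4.1), with $\lambda=\varepsilon\Gamma+iv_0$.

Apply (4.1) at $\Omega_j$ and use Plancherel's theorem. If the partition is fine enough in terms of $C_\eta$, the error from freezing the coefficients is absorbed. Summing over $j$ gives $G\le C_\eta'(F+\varepsilon G)$. For small $\varepsilon$, therefore,
$$G\le C_\eta''F.\tag{4.2}$$

**Low frequencies.** Suppose that $\varepsilon\Gamma\le\eta$ and that $g$ has Fourier support in $|(v_0,k)|\le2\eta$. Constants without a subscript are now independent of $\eta$. Write $g=c+\varphi_B+h$, with $B\perp\Omega$ and $h\in\mathcal N^\perp$ pointwise. Put
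$$\partial=\varepsilon\nabla_{t,x},\qquad Z=\|\partial(c,B)\|_{L^2},\qquad R=\eta Z+\varepsilon\Gamma G+F .$$
The support condition and the commutator bound give
$$\|\partial h\|_{\mathcal X}\le C\eta\|h\|_{\mathcal X}+C_\eta\varepsilon G,\qquad\|\partial^2B\|\le C\eta Z+C_\eta\varepsilon G .$$
Take $\Gamma_0\ge C_\eta$. Since $K$ is even, $B'=P_{\Omega^\perp}(B-K_\varepsilon*B)$ satisfies $\|B'\|\le C\|\partial^2B\|\le CR$. The equation reads
$$\mathcal Tg+\varepsilon\Gamma g+Ah+A\varphi_{B'}=O(F+\varepsilon G)\quad\text{in }\mathcal X'.\tag{4.3}$$
Thus $Ah+\mathcal T(c+\varphi_B)=O(R+\eta\|h\|_{\mathcal X})$. Applying $S$ and $\Pi_0$, we find for small $\eta$ that $\|h\|_{\mathcal X}\le C(Z+R)$ and
$$h=h^0+O(R)\ \text{ in }\mathcal X,\qquad h^0:=-S\mathcal T(c+\varphi_B),\qquad\Pi_0\mathcal T(c+\varphi_B)=O(R).\tag{4.4}$$

Pair (4.3) with $g-\chi_B=c+\psi_B+h$ in $L^2(M\,d\omega\,dx\,dt)$. We use four facts.

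- The operator $\mathcal T$ is skew-adjoint up to $O(\varepsilon)$.
- We have $\langle\mathcal T(c+\varphi_B),\chi_B\rangle=O(\varepsilon G^2)$. Indeed, $\chi_B$ is orthogonal to affine functions, and $\langle\omega_i\omega_j\chi_B\rangle=(\sigma D/\kappa)(\Omega_iB_j+\Omega_jB_i)$. Since $B\cdot\Omega=0$, the integrand in $(t,x)$ is $(\varepsilon D/\kappa)(\frac12\Omega\cdot\nabla_x|B|^2-B\otimes B:\nabla_x\Omega)$. Now integrate by parts.
- We have $\langle g,g-\chi_B\rangle=\|g\|^2-\langle h,\chi_B\rangle\ge\frac12\|g\|^2$.
- We have $\langle Ah,\psi_B\rangle=0$ and $\langle A\varphi_{B'},\psi_B\rangle=a_*\int(B-K_\varepsilon*B)\cdot B$. By Taylor expansion of $\hat K$, the latter is at least $c_K\|\varepsilon\nabla_xB\|^2-CR^2$ for some $c_K>0$.

Together with (4.4), these give, for any fixed $C_*$,
$$\tfrac12\varepsilon\Gamma\|g\|^2+\mathcal Q\le C(FG+\varepsilon G^2+RZ+R^2),\tag{4.5}$$
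where
$$\mathcal Q=\|\nabla h^0\|^2+\langle h^0,\mathcal T\chi_B\rangle+c_K\|\varepsilon\nabla_xB\|^2+C_*\|\Pi_0\mathcal T(c+\varphi_B)\|^2 .$$
Up to lower-order terms, $\mathcal Q$ is a quadratic form in $\partial(c,B)$ with smooth coefficients. In the notation of Lemma 4, its principal symbol is
$$\|\nabla h_*\|^2+\langle h_*,V\chi_B\rangle+c_K|k|^2|B|^2+C_*\|\Pi_0V(c+\varphi_B)\|^2 .$$
For unit vectors $(v_0,k)$ and $(c,B)$, Lemma 4 shows that the first three terms have positive sum wherever the fourth vanishes. By compactness, the symbol is uniformly positive once $C_*$ is large.

This is the Legendre–Hadamard condition. The classical Gårding inequality, applied in local frames of $\Omega^\perp$, gives $\mathcal Q\ge Z^2/C-C\varepsilon^2G^2$.

Since $G^2\le C(\|g\|^2+Z^2+R^2)$, inequality (4.5) now yields
$$\varepsilon\Gamma G^2+Z^2\le C\big(FG+F^2+\varepsilon G^2+\eta^2Z^2+\eta\,\varepsilon\Gamma G^2\big).$$
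Fix $\eta$ small, and then take $\Gamma_0$ large. The last three terms are absorbed, and we obtain
$$\varepsilon\Gamma G\le CF.\tag{4.6}$$

**Conclusion.** If $\varepsilon\Gamma\ge\eta$, use (4.2). Otherwise, split $g$ with a smooth frequency cutoff and apply (4.2) and (4.6) to the two parts. The commutator bound gives $\varepsilon\Gamma G\le C(F+\varepsilon G)$. Enlarging $\Gamma_0$ finishes the proof. ∎

From now on, $\|\cdot\|$ is the $L^2_{x,\omega}$ norm and $\|\cdot\|_{-1}$ is the $L^2_xH^{-1}_\omega$ norm.

**Corollary 6.** *Let $T_1\le T$ and $g\in C([0,T_1];L^2)\cap L^2_{t,x}H^1_\omega$. Suppose that $g(0)=0$ and*
$$\|\mathcal P_0g(t)\|_{-1}\le C_1\varepsilon\|g(t)\|+\mu\qquad\text{on }[0,T_1].$$
*Then $\sup_{t\le T_1}\|g(t)\|\le C\varepsilon^{-3/2}\mu$ for small $\varepsilon$. The constants may depend on $C_1$, but not on $T_1$ or $\mu$.*

*Proof.* Extend $g$ by zero for $t<0$, and by solving $\mathcal P_0g=0$ for $t>T_1$. The basic energy estimate is
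$$\varepsilon\frac d{dt}\|g\|^2+\|\nabla g\|^2\le C\big(\|g\|^2+\|\mathcal P_0g\|_{-1}^2\big).\tag{4.7}$$
It shows that $e^{-\Gamma t}g\in\mathcal X$ for $\Gamma\ge C/\varepsilon$.

Suppose $e^{-(\Gamma+1)t}g\in\mathcal X$. Apply Proposition 5 to $\min(1,e^{n-t})e^{-\Gamma t}g$. The cutoff contributes a relative error of size $\varepsilon$, which is absorbed if $\Gamma$ exceeds a fixed constant. Letting $n\to\infty$ gives $e^{-\Gamma t}g\in\mathcal X$.

We can therefore descend to a fixed large $\Gamma$, chosen so that the term $C_1\varepsilon\|g\|$ is also absorbed. Proposition 5 then bounds the $\mathcal X$ norm of $g$ on $[0,T_1]$ by $C\mu/\varepsilon$. Integrating (4.7) gives the claim. ∎

## 5. Proof of Theorem B

**Lemma 7.** *There is a smooth function $f^a$ with $f^a(0)=f^0(0)$ such that, uniformly on $[0,T]\times\mathbb T^d\times\mathbb S$,*
$$|f^a-f^0|\le C\varepsilon,\qquad|\mathcal Tf^a-Q_\varepsilon(f^a)|\le C\varepsilon^6 .$$

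*Proof.* We take
$$f^a=f^0+\sum_{i=1}^5\varepsilon^i\big(f^i(t)+\tilde f^i(t/\varepsilon)\big),$$
where the initial layers $\tilde f^i(s)$ decay exponentially together with all their derivatives.

Let $Q$ be the collision operator with $K_\varepsilon$ replaced by the Dirac mass. Put $\mathsf L=Q'(f^0)=M\mathcal L_{0,1}M^{-1}$ and $\mathsf P=M\Pi_0M^{-1}$. On $\ker\mathsf P$, the elliptic operator $\mathsf L$ is invertible and $e^{s\mathsf L}$ decays exponentially in every Sobolev norm. By rotation equivariance, the dependence on $(t,x)$ is smooth.

*Outer terms.* For smooth $j$, the difference $K_\varepsilon*j-j$ has an expansion in powers of $\varepsilon$ beginning at order $\varepsilon^2$. Collecting powers gives
$$\mathsf Lf^{i+1}=(\partial_t+\omega\cdot\nabla_x)f^i-G^{i+1}(f^0,\dots,f^i),\qquad G^1=0.\tag{5.1}$$
The function $f^i$ enters $G^{i+1}$ only through $\frac12Q''(f^1,f^1)$ if $i=1$, and only through $Q''(f^1,f^i)$ if $i\ge2$. Equation (5.1) determines $(I-\mathsf P)f^{i+1}$, provided $\mathsf P$ annihilates its right side.

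For $i=0$, this condition is (SOH), as computed in [8]. For $i\ge1$, it is an equation for $\mathsf Pf^i=M(c+\varphi_B)$, with principal part
$$\partial_tc+c_1\Omega\cdot\nabla_xc+\sigma\nabla_x\cdot B,\qquad P_{\Omega^\perp}(\partial_tB+c_2\Omega\cdot\nabla_xB+\sigma\nabla_xc).$$
This equation is linear even for $i=1$. Indeed, differentiating $Q=0$ twice along a curve of equilibria gives $\mathsf PQ''(n,n)=0$ for $n\in\ker\mathsf L$. So we have a linear symmetric hyperbolic system, which has a smooth solution on $[0,T]$ for any smooth initial value.

*Initial layers.* Set $t=\varepsilon s$ and expand the outer terms at $t=0$. This gives
$$\partial_s\tilde f^i=\mathsf L|_{t=0}\tilde f^i+H^i.$$
Here $H^i$ depends only on terms of index less than $i$. Each of its terms contains an earlier layer as a factor, with coefficients growing at most polynomially in $s$. So $H^i$ decays exponentially. Choose, with $\mathsf P$ evaluated at $t=0$,
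$$\mathsf P\tilde f^i(s)=-\int_s^\infty\mathsf PH^i,\qquad(I-\mathsf P)\tilde f^i(0)=-(I-\mathsf P)f^i(0),\qquad\mathsf Pf^i(0)=-\mathsf P\tilde f^i(0).$$
Then $\tilde f^i$ decays exponentially and $f^i(0)+\tilde f^i(0)=0$. This closes the induction. Taylor's formula bounds the residual by $C\varepsilon^6$. ∎

The next lemma serves for both limits.

**Lemma 8.** *Suppose that $f,Z\in C([0,T_1];L^2)\cap L^2_{t,x}H^1_\omega$, with $T_1\le T$ and $Z(0)=f(0)-f^a(0)$. Suppose also that, on $[0,T_1]$,*
$$\|f-f^a\|\le\varepsilon^4,\qquad\|Z\|\le\varepsilon^6,\qquad\|\mathcal T(f-Z)-Q_\varepsilon(f)+\Delta_\omega Z\|_{-1}\le C_1\varepsilon^6 .$$
*Then, for small $\varepsilon$, $\|f-f^a\|\le C\varepsilon^{9/2}$ on $[0,T_1]$.*

*Proof.* Put $W=f-f^a$. Since $\|K_\varepsilon*j[W]\|_\infty\le C\varepsilon^{-3/2}\|W\|\le C\varepsilon^{5/2}$, the first hypothesis alone gives
$$K_\varepsilon*j[f]=c_1\rho\Omega+O(\varepsilon).\tag{5.2}$$
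Expanding the normalization, we get
$$\Omega_\varepsilon[f]-\Omega_\varepsilon[f^a]=\frac{P_{\Omega^\perp}K_\varepsilon*j[W]}{c_1\rho}+O(\varepsilon)\,|K_\varepsilon*j[W]| .$$
Using $\kappa/c_1=\sigma^{-2}$ and the commutator bound, we obtain
$$Q_\varepsilon(f)-Q_\varepsilon(f^a)=-MA(I-\Pi K_\varepsilon*)(W/M)+O(\varepsilon\|W\|)\qquad\text{in }\|\cdot\|_{-1}.$$
The linear operator on the right differs from $\Delta_\omega$ by a uniformly bounded map from $L^2$ to $L^2_xH^{-1}_\omega$. Also $\mathcal TM=O(\varepsilon)$. Hence $g=(W-Z)/M$ satisfies $g(0)=0$ and
$$\|\mathcal P_0g\|_{-1}\le C\varepsilon\|g\|+C\varepsilon^6.$$
Corollary 6 gives the result. ∎

To prove Theorem B, replace $J/|J|$ in (K) by $J/\max(|J|,c_*)$, where $c_*=\frac12c_1\min\rho$. The modified field is bounded and depends on $f$ in a Lipschitz way from $L^2$ to $L^\infty$. The energy estimate and the contraction principle give a unique global solution.

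Let $Z$ solve $\mathcal TZ=\Delta_\omega Z$ with $Z(0)=f(0)-f^0(0)$. Then $\|Z\|\le\varepsilon^6$. As long as $\|f-f^a\|\le\varepsilon^4$, the modification is inactive by (5.2), and Lemma 8 improves the bound to $C\varepsilon^{9/2}$. By continuity, the bound holds on all of $[0,T]$.

Any other solution agrees with this one as long as its flux exceeds $c_*$, and hence on $[0,T]$. ∎

## 6. Proof of Theorem A

Put $\ell=\varepsilon^8$ and $\ell'=\varepsilon^{13}$. Let $\zeta\ge0$ be a standard mollifier supported in $|x|<\ell$. Let $\vartheta(\omega\cdot\omega')\ge0$ be a standard zonal mollifier supported in $|\omega-\omega'|<\ell'$. Define
$$f^N=\frac1N\sum_i\zeta_i\vartheta_i,\qquad\zeta_i=\zeta(x-X_i),\qquad\vartheta_i=\vartheta(\omega\cdot\omega_i).$$
Let $T_1$ be the first time at which $\|f^N-f^a\|\ge\varepsilon^4$, or $T$ if there is no such time.

**The alignment directions.** We have $j[f^N]=\theta_0N^{-1}\sum_j\zeta_j\omega_j$ for a constant $\theta_0\in[\frac12,1]$. Hence, for $|x-X_i|<\ell$,
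$$|J_i-\theta_0^{-1}K_\varepsilon*j[f^N](x)|\le(\operatorname{osc}_{2\ell}K_\varepsilon)*\Big(\int f^Nd\omega\Big)(x).$$
The function $\operatorname{osc}_{2\ell}K_\varepsilon$ has $L^1$ norm $O(\varepsilon^7)$ and $L^\infty$ norm $O(\varepsilon^{-3})$, and so $L^2$ norm $O(\varepsilon^2)$. Writing $f^N=f^a+(f^N-f^a)$, we see that the right side is $O(\varepsilon^6)$ whenever $\|f^N-f^a\|\le\varepsilon^4$. By (5.2), at such times $J_i\ne0$ and
$$J_i/|J_i|=\Omega_\varepsilon[f^N](x)+O(\varepsilon^6)\qquad\text{wherever }\zeta_i\ne0.\tag{6.1}$$

**The equation for $f^N$.** Apply Itô's formula. There are three drift terms.

- *Diffusion.* We have $\Delta_{\omega_i}\vartheta_i=\Delta_\omega\vartheta_i$ exactly.
- *Transport.* We have $|\nabla\zeta|\le C\ell^{-d-1}\zeta*\mathbf 1_{B_{2\ell}}$. So replacing $\varepsilon\omega_i\cdot\nabla\zeta_i$ by $\varepsilon\omega\cdot\nabla\zeta_i$ costs at most $C\varepsilon(\ell'/\ell)\|f^N\|\le C\varepsilon^6$ in $L^2$.
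- *Alignment.* For a unit vector $U$, let $\mathsf R=U\otimes\omega_i-\omega_i\otimes U$. Rotation invariance gives $P_{\omega_i^\perp}U\cdot\nabla_{\omega_i}\vartheta_i=-\nabla_\omega\cdot(\vartheta_i\mathsf R\omega)$. On the support of $\vartheta_i$, $\mathsf R\omega=P_{\omega^\perp}U+O(\ell')$. By (6.1), the alignment term therefore agrees with that of $Q_\varepsilon(f^N)$, up to the divergence of a field bounded pointwise by $C\varepsilon^6f^N$.

Thus, before $T_1$,
$$\varepsilon\,df^N+\varepsilon\,\omega\cdot\nabla_xf^N\,dt=\big(Q_\varepsilon(f^N)+F\big)dt+\varepsilon\,d\mathsf M,\qquad\|F\|_{-1}\le C\varepsilon^6.\tag{6.2}$$
Here $\mathsf M$ is the martingale part of $f^N$. It is defined on all of $[0,T]$ and is smooth in $(x,\omega)$. Since the Brownian motions are independent, its $L^2$ quadratic variation is at most
$$CN^{-1}\varepsilon^{-1}\ell^{-d}(\ell')^{-d-1}\le C\varepsilon^{-77}/N.$$

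**Removing the noise.** Let $Z$ solve
$$dZ+\omega\cdot\nabla_xZ\,dt=\varepsilon^{-1}\Delta_\omega Z\,dt+d\mathsf M,\qquad Z(0)=f^N(0)-f^0(0).$$
The mean of $Z$ solves the equation without noise, so $\|\mathbb EZ(t)\|\le\|\mathbb EZ(0)\|\le C\varepsilon^8$. By independence, the $L^2$ variance of $Z(0)$ is at most $C\ell^{-d}(\ell')^{1-d}/N$. Itô's formula and the Burkholder–Davis–Gundy inequality give
$$\mathbb E\sup_{t\le T}\|Z-\mathbb EZ\|^2\le C\varepsilon^{-77}/N .$$
Hence $\sup_{t\le T}\|Z\|\le\varepsilon^6$ with probability at least $1-C\varepsilon^{-89}/N$.

On this event $T_1>0$. The martingale cancels in $f^N-Z$, so by (6.2) Lemma 8 applies pathwise. It gives $\|f^N-f^a\|\le C\varepsilon^{9/2}<\varepsilon^4$ on $[0,T_1]$. Therefore $T_1=T$, and no $J_i$ vanishes.

Finally, the empirical measure is within $C\varepsilon^8$ of $f^N$ in $W_1$, and $\|f^N-f^0\|\le C\varepsilon$. This proves Theorem A. ∎
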